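\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}

\def\bP{\mathbb{P}}
\def\bA{\mathbb{A}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\Ssm{S_{\mathrm{sm}}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Nuc}{Nuc}

\title{Severi varieties and strange varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper extends Zak's classification of Severi varieties to algebraically closed fields of every characteristic: there are exactly four, of dimensions $2$, $4$, $8$ and $16$. The main obstacle is the possible failure of Terracini's lemma. We remove it by classifying the smooth strange varieties, that is, the smooth projective varieties whose tangent spaces have a common point. Using the nucleus subspace of the quadric Veronesean, we show that these are the linear spaces and the odd-dimensional quadrics in characteristic $2$. This was previously known for curves and for complete intersections. As a further consequence, we obtain the cohomological characterisation of projective spaces and quadrics in every characteristic, for very ample line bundles.
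\end{abstract}

\textbf{Keywords:} Severi Varieties, Strange Varieties, Nucleus, Veronese Variety, Secant Variety

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\geq 0$. A {\it Severi variety} is a smooth variety $X\subset\bP^N$ over $k$, of dimension $n>0$ and spanning $\bP^N$, such that $N=\frac32n+2$ and the secant variety of $X$ is not $\bP^N$. These are the extremal cases of Zak's theorem on linear normality, which holds in every characteristic and says that the secant variety fills the space when $N<\frac32n+2$.

For $p=0$, Severi \cite{severi} showed that the Veronese surface is the only example with $n=2$, and Zak \cite[Chapter IV]{zak} proved that there are four examples in all. Other proofs can be found in \cite{LV,landsberg,chaput,russo}. They depend on Terracini's lemma and on biduality, both of which can fail for $p>0$. In positive characteristic, Dale \cite{dale} treated surfaces. Schillewaert and Van Maldeghem \cite{SVM} characterised the four varieties over any field by incidence axioms, and they point out that they do not attempt to extend Zak's theorem as a statement about secant varieties.

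Characteristic $2$ is exceptional already for the Veronese surface. The tangent lines of each of its conics pass through a nucleus, and these nuclei form a plane. Alnajjarine and Lavrauw \cite{AL} classified the nets of conics containing a double line over finite fields of even order by lifting them to the space of the Veronese surface and locating them with respect to this plane. Their arguments rest on the fact that a point of the nucleus plane determines a conic of the surface, and hence a line. Such nuclei lead us to consider {\it strange} varieties, whose tangent spaces at smooth points all pass through one point. We then show that a Severi variety violating Terracini's lemma would be strange. This leads to our main result.

\begin{Theorem}\label{severi}
Over an algebraically closed field of any characteristic there are exactly four Severi varieties, up to projective equivalence. They are listed in Table \ref{table}.
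\end{Theorem}

\begin{table}[ht]
\centering
\begin{tabular}{lccl}
\toprule
$X$ & $n$ & $N$ & Equation of the secant variety\\ \midrule
Veronese surface & $2$ & $5$ & determinant of a symmetric $3\times3$ matrix\\
Segre variety $\bP^2\times\bP^2$ & $4$ & $8$ & determinant of a $3\times 3$ matrix\\
Grassmannian of lines of $\bP^5$ & $8$ & $14$ & Pfaffian of an alternating $6\times6$ matrix\\
Cayley plane $\mathcal{E}_{6,1}$ & $16$ & $26$ & the $E_6$-invariant cubic form\\ \bottomrule
\end{tabular}
\caption{\label{table}The Severi varieties.}
\end{table}

Smooth strange varieties have been classified among curves by Lluis \cite{lluis} and Samuel \cite{samuel}, among hypersurfaces by Kleiman and Piene \cite{KP}, and among complete intersections by Furukawa \cite{furukawa}. Our second result settles the general case.

\begin{Theorem}\label{strange}
A smooth projective variety $X\subset\bP^N$ of dimension $n>0$ is strange if and only if either $X$ is linear, or $p=2$, $n$ is odd and $X$ is a quadric hypersurface in its span.
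\end{Theorem}

These quadrics are known counterexamples in characteristic $2$ to the characterisations of projective spaces and quadrics due to Mori--Sumihiro \cite{MS}, Wahl \cite{wahl} and Araujo--Druel--Kov\'acs \cite{ADK}. For very ample line bundles we find all the exceptions.

\begin{Theorem}\label{wahl}
Let $X$ be a smooth projective variety of dimension $n$, let $L$ be a very ample line bundle, and let $1\leq r\leq n$. Then $H^0(X,\bigwedge^rT_X\otimes L^{-r})\neq0$ if and only if one of the following holds:
\begin{itemize}
\item[(i)] $(X,L)\cong(\bP^n,\cO(1))$;
\item[(ii)] $L$ embeds $X$ as a quadric in $\bP^{n+1}$, and either $r=n$, or $p=2$ and $n-r$ is even.
\end{itemize}
\end{Theorem}

Section \ref{pre} fixes the notation and states the results that we quote. Theorems \ref{strange} and \ref{wahl} are proved in Section \ref{main1}, and Theorem \ref{severi} in Section \ref{main2}. Section \ref{comparison} relates the proofs to earlier ones.

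\section{Preliminaries}\label{pre}

Varieties are reduced and irreducible, and a {\it general} point is one in a suitable dense open set. We write $\langle\,\cdot\,\rangle$ for the projective span and $T_xX$ for the embedded Zariski tangent space. A cone lies in its tangent space at a vertex, so a cone which is smooth at a vertex is linear.

\subsection{Joins and contact loci}

The {\it join} $S(Y,Y')$ of two subvarieties of $\bP^N$ is the closure of the union of the lines $\langle y,y'\rangle$ with $y\in Y$, $y'\in Y'$ and $y\neq y'$. The {\it secant variety} of $X$ is $S(X,X)$. For $X$ smooth, the {\it contact locus} of a hyperplane $H$ is
\[
X_H=\{x\in X : T_xX\subset H\}.
\]

The connectedness theorem of Fulton and Hansen \cite{FH} holds in every characteristic. It states that if $Z$ is a complete variety and $\phi:Z\to\bP^r\times\bP^r$ is a morphism with $\dim\phi(Z)>r$, then the preimage of the diagonal is connected. The following consequence is due to Zak \cite[Chapter I]{zak}. We include his proof, which does not depend on $p$.

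\begin{Lemma}\label{tangency}
Let $X\subset\bP^N$ be a smooth projective variety of dimension $n>0$, let $H$ be a hyperplane not containing $X$, and let $Y\subset X_H$ be a closed subvariety. Then $\dim S(Y,X)=\dim Y+n+1$.
\end{Lemma}

\begin{proof}
Suppose that $m=\dim S(Y,X)\leq\dim Y+n$. The join contains $X$ and every $T_yX$ with $y\in Y$. Since $T_yX\subset H$ and $X\not\subset H$, we have $m>n$ and $\dim (S(Y,X)\cap H)=m-1$. A general subspace $M$ of dimension $N-m$ therefore misses $X$ and all these tangent spaces, but meets a line $\langle y,x\rangle$ with $y\in Y$, $x\in X$, $y\neq x$.

The projection $\phi:X\to\bP^{m-1}$ from $M$ is finite, and it is unramified at the points of $Y$. By the connectedness theorem, $\{(a,b)\in Y\times X:\phi(a)=\phi(b)\}$ is connected. However, the diagonal of $Y$ is open and closed in this set and does not contain $(y,x)$.
\end{proof}

\subsection{Nuclei and the quadric Veronesean}\label{nuclei}

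The {\it nucleus} $\Nuc(X)$ is the intersection of the tangent spaces at the smooth points of $X$. Thus $X$ is strange when $\Nuc(X)\neq\emptyset$. The nucleus of a smooth quadric is the radical of its polar form. It is a point if $p=2$ and the dimension is odd, and it is empty otherwise.

\begin{Theorem}[{\cite[Theorem 7]{KP}; see also \cite[Theorem 1.1]{furukawa}}]\label{hypersurface}
A smooth non-linear hypersurface of positive dimension is strange if and only if $p=2$ and it is a quadric of odd dimension.
\end{Theorem}

Let $p=2$, and let $\nu$ be the Veronese map which sends a point of $\bP^m$ to the symmetric matrix $(x_ix_j)$. The image of a line $\ell=\langle a,b\rangle$ is a conic with nucleus
\begin{equation}\label{plucker}
(a_ib_j+a_jb_i)_{i,j}.
\end{equation}
This point lies in the {\it nucleus subspace}, which consists of the matrices with zero diagonal. Its entries are the Pl\"ucker coordinates of $\ell$, so the nucleus of $\nu(\ell)$ determines $\ell$. The entries are also the values of the forms $d(x_ix_j)$ at $a$ on the tangent vector $b$.

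\subsection{Mazzocca--Melone sets}

The last step of the classification uses the following result, which we state for our field $k$.

\begin{Theorem}[{\cite[Main Corollary]{SVM}}]\label{MM}
Let $\delta\geq1$, let $X$ be a set of points spanning $\bP^N$ with $N\geq 3\delta+2$, and let $\Xi$ be a set of $(\delta+1)$-dimensional subspaces, each meeting $X$ in a smooth $\delta$-dimensional quadric. Suppose that:
\begin{itemize}
\item[(MM1)] any two points of $X$ lie in a member of $\Xi$;
\item[(MM2)] the intersection of two distinct members of $\Xi$ is contained in $X$;
\item[(MM3)] for each $x\in X$, the tangent spaces at $x$ to the quadrics through $x$ span a subspace of dimension at most $2\delta$.
\end{itemize}
Then $X$ is projectively equivalent to one of the varieties in Table \ref{table}.
\end{Theorem}

\section{Smooth varieties with a nucleus}\label{main1}

\subsection{The classification}

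Let $X\subset\bP^N$ be a smooth non-linear strange variety of dimension $n>0$. We may assume that $X$ spans $\bP^N$. Put $m=N-1$, and choose coordinates $(x_0,\ldots,x_m,t)$ such that $v=(0,\ldots,0,1)$ lies in $\Nuc(X)$. The homogeneous ideal $I$ of $X$ is then stable under $\partial/\partial t$.

Our first lemma turns the smoothness of $X$ into the non-vanishing of a differential form.

\begin{Lemma}\label{quotient}
We have $p>0$, and there is a power $q>1$ of $p$ with the following property. Let $C\subset\bA^{N+1}$ be the image of the affine cone over $X$ under the finite map $(x,t)\mapsto(x,u)=(x,t^q)$. Then:
\begin{itemize}
\item[(i)] $C\setminus\{0\}$ is smooth, and the restriction of $du$ to it has no zeros;
\item[(ii)] $dx_0,\ldots,dx_m$ span the cotangent space at a general point of $C$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $K$ be the subfield generated by the $x_i$ in the fraction field of $k[x,t]/I$. As $X$ is smooth and non-linear, it is not a cone with vertex $v$, so $t$ is algebraic over $K$. It is inseparable, for otherwise its minimal polynomial would give $F\in I$ with $\partial F/\partial t\notin I$. Let $q$ be its degree of inseparability. The function field $K(t^q)$ of $C$ is separable over $K$, which proves (ii).

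The elements $1,t,\ldots,t^{q-1}$ are linearly independent over $K(t^q)$. So if $\sum_{i<q}t^iF_i(x,t^q)$ lies in $I$, then each $F_i$ lies in the ideal $\mathfrak a$ of $C$. Hence $I$ is generated by the polynomials $G(x,t^q)$ with $G\in\mathfrak a$. Since $X$ is smooth, the matrix $(\partial G/\partial x_i)_{G\in\mathfrak a,\,i}$ has rank $N-n$ at each non-zero point of $C$. This is the codimension of $C$, so the point is smooth and the column $(\partial G/\partial u)$ is a combination of the columns $(\partial G/\partial x_i)$. Such a combination gives a tangent vector on which $du=1$.
\end{proof}

The variety $C$ is stable under the action $(x,u)\mapsto(\lambda x,\lambda^qu)$ of $k^*$. Let $W$ be the vector space of $1$-forms on $\bA^{N+1}$ spanned by
\[
du\qquad\text{and}\qquad M(x)\,(x_i\,dx_j-x_j\,dx_i),
\]
where $M$ runs over the monomials of degree $q-2$. These forms have weight $q$, and they vanish on the vector $(x,qu)=(x,0)$ tangent to the $k^*$-orbit.

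The slice $C_1=C\cap\{x_0=1\}$ is a smooth variety of dimension $n$, because $C\cap\{x_0\neq0\}\cong k^*\times C_1$. By Lemma \ref{quotient}(ii), after renumbering there is a dense open set $U\subset C_1$ on which $dx_1,\ldots,dx_n$ form a basis of the cotangent bundle. Put
\[
\cI=\{(y,\omega)\in U\times W:\ \omega|_U\text{ vanishes at }y\},
\]
and let $\rho:\cI\to W$ be the projection. The forms $dx_i|_U$ are restrictions of elements of $W$. Therefore $\cI$ is a vector bundle over $U$ of rank $\dim W-n$, and hence a smooth variety of dimension $\dim W$.

For $(y,\omega)\in\cI$, write $\omega|_U=\sum_{i=1}^n h_i\,dx_i$, and let $\nabla_y\omega$ be the map from tangent vectors to cotangent vectors at $y$ with matrix $(\partial h_i/\partial x_j)(y)$. The tangent space of $\cI$ at $(y,\omega)$ consists of the pairs $(\tau,\eta)$, with $\tau$ tangent to $U$ at $y$ and $\eta\in W$, such that
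\begin{equation}\label{tangentI}
\nabla_y\omega(\tau)+\eta|_U(y)=0.
\end{equation}

\begin{Lemma}\label{notdominant}
The map $\rho$ is not dominant. Consequently, $\nabla_y\omega$ is singular for every $(y,\omega)\in\cI$.
\end{Lemma}

\begin{proof}
Let $D\subset W$ be the set of forms whose restriction to $C\setminus\{0\}$ has a zero. Vanishing at the image of a non-zero vector of the cone over $X$ is a closed condition, since $C\setminus\{0\}$ is smooth. It depends only on the corresponding point of $X$. Thus $D$ is the projection of a closed subset of $X\times W$, and it is closed because $X$ is complete. By Lemma \ref{quotient}(i), $du\notin D$.

The tangent space of $C$ at $y\in U$ is spanned by the tangent space of $U$ and the vector $(x,0)$. Hence $\rho(\cI)\subset D\neq W$. If some $\nabla_y\omega$ were invertible, then $\rho$ would be \'etale at $(y,\omega)$ by \eqref{tangentI}, and hence dominant.
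\end{proof}

\begin{proof}[Proof of Theorem \ref{strange}]
The listed varieties are strange. For the converse, let $X$ be as above. Fix $y\in U$, and put $z_i=x_i-x_i(y)$ on $U$ for $1\leq i\leq n$.

If $q\geq3$, then $\sum z_i\,dz_i$ is the restriction of an element of $W$. Its matrix $\nabla_y$ is the identity, contrary to Lemma \ref{notdominant}. Hence $q=p=2$, and $W$ is spanned by $du$ and the forms $d(x_ix_j)$. In particular, $W$ contains a form restricting to
\begin{equation}\label{hessian}
d\,(z_1z_2+z_3z_4+\cdots+z_{2s-1}z_{2s}),\qquad s=\lfloor n/2\rfloor,
\end{equation}
for which $\nabla_y$ has rank $2s$. By Lemma \ref{notdominant} again, $n$ is odd.

Let $\cI_1\subset\cI$ be the dense open set on which $\nabla_y\omega$ has a one-dimensional kernel, and let $\tau=\tau(y,\omega)$ span this kernel. Linear changes of $z_1,\ldots,z_n$ in \eqref{hessian} show that every tangent direction at every point of $U$ occurs as $\tau$. The forms in $W$ are closed, so $\nabla_y\omega$ is symmetric and its image is the annihilator of $\tau$. By \eqref{tangentI}, the image of $d\rho$ at $(y,\omega)\in\cI_1$ is the hyperplane
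\begin{equation}\label{image}
\{\eta\in W:\ \eta(\tau)=0\}.
\end{equation}
It follows that the closure $D_0$ of $\rho(\cI)$ is a hypersurface of $W$.

Let $\cI_2\subset\cI_1$ be the dense open set on which $\omega$ is a smooth point of $D_0$. On $\cI_2$, the hyperplane \eqref{image} is the tangent space of $D_0$ at $\omega$, and $\rho:\cI_2\to D_0$ is smooth of relative dimension $1$. Fix $(y,\omega)\in\cI_2$. The component through this point of the fibre over $\omega$ is a smooth curve $\Gamma\subset U$, and the hyperplane \eqref{image} is constant along $\Gamma$.

Let $\pi:U\to\bP^m$ be the unramified map given by $(x_0,\ldots,x_m)$, and let $Z$ be the closure of its image. This is the projection of $X$ from $v$, and $\dim Z=n$. For $y'\in\Gamma$, let $\ell(y')$ be the line through $\pi(y')$ in the direction $d\pi(\tau(y',\omega))$. By \eqref{plucker}, the values of the forms $d(x_ix_j)$ on $\tau(y',\omega)$ are the coordinates of the nucleus of the conic $\nu(\ell(y'))$. Since \eqref{image} is constant along $\Gamma$, so is this nucleus, and therefore so is the line $\ell(y')$. Thus $\pi(\Gamma)\subset\ell(y)$, and $\ell(y)\subset Z$ because $\pi(\Gamma)$ is infinite.

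As $\cI_2$ is dense in $\cI_1$, this applies to a general tangent direction at a general point $y$. So $Z$ contains a linear space of dimension $n$, and is equal to it. Since $Z$ spans $\bP^m$, we get $m=n$. Hence $X$ is a hypersurface, and Theorem \ref{hypersurface} applies.
\end{proof}

\begin{Corollary}
Let $X\subset\bP^N$ be a non-linear strange projective variety. Then $\dim\Sing X\geq\dim\Nuc(X)$, unless $p=2$ and $X$ is a quadric in its span.
\end{Corollary}

\begin{proof}
Put $r=\dim\Nuc(X)$. As $X$ is non-linear, $r<\dim X$. If $\dim\Sing X<r$, then by Bertini's theorem a general linear section of codimension $r$ is a smooth variety of the same degree as $X$. It is strange, so Theorem \ref{strange} gives $p=2$ and $\deg X=2$.
\end{proof}

\subsection{Twisted vector fields}

\begin{proof}[Proof of Theorem \ref{wahl}]
Embed $X$ in $\bP^N$ by $L$, and let $\xi$ be a non-zero section of $\bigwedge^rT_X\otimes L^{-r}$. We use induction on $r$. If $r=n=1$, then $\deg L\leq\deg T_X\leq2$, so $X$ is a line or a conic. From now on let $n\geq2$. The divisor $X_a$ of a general $a\in H^0(X,L)$ is then smooth and irreducible, and $da$ is a well-defined section of $(\Omega_X\otimes L)|_{X_a}$.

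Let $r=1$. For $a,b\in H^0(X,L)$, put $[a,b]=\xi(a\,db-b\,da)\in H^0(X,L)$. Choose a basis $a_0,\ldots,a_N$ of general sections. The regular function $\xi(da_i)$ on $X_{a_i}$ is a constant $c_i$, so $[a_i,a_j]+c_ia_j$ is a scalar multiple of $a_i$. Interchanging $i$ and $j$ gives
\[
[a_i,a_j]=c_ja_i-c_ia_j .
\]
The forms $a_i\,da_j-a_j\,da_i$ generate $\Omega_{\bP^N}(2)$. Hence $\xi$ is the restriction to $X$ of the section $\sum c_i\,\partial/\partial a_i$ of $T_{\bP^N}(-1)$. Thus $(c_0,\ldots,c_N)$ is a point of $\Nuc(X)$, and Theorem \ref{strange} gives the conclusion.

Let $r\geq2$. Contracting $\xi$ with $da$ gives a section of $\bigwedge^{r-1}T_{X_a}\otimes L^{1-r}$. The pairs $(x,a)$ with $x\in X_a$ form an irreducible variety, and the contraction is non-zero on a non-empty open subset of it. So the section is non-zero for general $a$. Passing from $(X,r)$ to $(X_a,r-1)$ preserves the degree and $n-r$, and the induction hypothesis applies.

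Conversely, $T_{\bP^n}(-1)$ is globally generated. On a smooth quadric, $T_X(-1)$ has trivial determinant, so $\bigwedge^r(T_X(-1))\cong\bigwedge^{n-r}(\Omega_X(1))$. This settles the case $r=n$. If $p=2$, the polar form induces an alternating form of rank $2\lfloor n/2\rfloor$ on $T_X(-1)$, whose fibre at $x$ is $x^\perp/x$. For $n-r$ even, its Pfaffians of order $n-r$ define a non-zero section of $\bigwedge^{n-r}(\Omega_X(1))$.
\end{proof}

\section{Severi varieties}\label{main2}

In this section $X\subset\bP^N$ is a Severi variety, with $n=2\delta$ and $N=3\delta+2$. We write $T_x$ for $T_xX$, $S$ for the secant variety, and $\Ssm$ for its smooth locus. The set
\[
\cA=\{(x,y,z):\ x,y\in X,\ x\neq y,\ z\in\langle x,y\rangle\setminus\{x,y\}\}
\]
is a variety of dimension $4\delta+1$ which dominates $S$. Its fibre over $z$ is denoted by $\cA_z$.

\subsection{Tangent hyperplanes}

We begin with some classical facts whose proofs are valid for every $p$.

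\begin{Lemma}\label{basic}
The following hold.
\begin{itemize}
\item[(i)] $X\subset\Sing S$, and $\langle T_x,T_y\rangle\subset T_zS$ for all $(x,y,z)\in\cA$.
\item[(ii)] Every contact locus has dimension at most $\delta$, and $S(Y,X)=S$ for each of its components $Y$ of dimension $\delta$.
\item[(iii)] $S$ is a hypersurface. If $z\in\Ssm$ and $H=T_zS$, then every component of $\cA_z$ has dimension $\delta$, and each of its two projections to $X$ is dense in a $\delta$-dimensional component of $X_H$.
\end{itemize}
\end{Lemma}

\begin{proof}
For $x\in X$, the cone $S(x,X)$ lies in $S$ and spans $\bP^N$, so $T_xS=\bP^N$. The second part of (i) follows by differentiating the addition map on affine cones. Part (ii) follows from Lemma \ref{tangency}, since $\dim S\leq3\delta+1$.

Let $z\in\Ssm$, and let $H\supset T_zS$ be a hyperplane. A component of $\cA_z$ has dimension at least $4\delta+1-\dim S\geq\delta$. Its projections to $X$ have finite fibres because $z\notin X$, and their images lie in $X_H$ by (i). By (ii), both inequalities are equalities. As $\cA_z\neq\emptyset$ for general $z$, this proves (iii).
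\end{proof}

The next theorem is Terracini's lemma for Severi varieties. It is the step that requires Theorem \ref{strange}.

\begin{Theorem}\label{terracini}
For general $x,y\in X$, the subspace $\langle T_x,T_y\rangle$ is a hyperplane.
\end{Theorem}

\begin{proof}
Let $\Lambda_x\cong\bP^{\delta+1}$ be the space of hyperplanes containing $T_x$, and let $X^*=\bigcup_x\Lambda_x$ be the dual variety. By Lemma \ref{basic}, $\Lambda_x\cap\Lambda_y\neq\emptyset$ for general $x,y$. If the theorem is false, then $\dim(\Lambda_x\cap\Lambda_y)\geq1$ for general $x,y$, and hence for all $x,y$.

Fix $x\in X$. The closed set $\{(y,H):H\in\Lambda_x\cap\Lambda_y\}$ has a component of dimension at least $2\delta+1$, and its fibres over $\Lambda_x$ have dimension at most $\delta$. This component therefore maps onto $\Lambda_x$, with all fibres of dimension $\delta$. Thus $\dim X_H=\delta$ for every $H\in X^*$. The variety $\{(x,H):H\in\Lambda_x\}$ has dimension $3\delta+1$, so $\dim X^*=2\delta+1$.

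Let $H\in X^*$, and let $Y$ be a $\delta$-dimensional component of $X_H$. Since $S(Y,X)=S$, a general $z\in S$ occurs in a triple $(y,x,z)\in\cA$ with $y\in Y$, and then $T_y\subset T_zS$. The existence of $y\in Y$ with $T_y\subset T_zS$ is a closed condition on $z\in\Ssm$, so it holds on all of $\Ssm$. Fixing $z\in\Ssm$ and $H_0=T_zS$, we conclude that $X_H\cap X_{H_0}\neq\emptyset$ for all $H\in X^*$.

In other words, the set $\{(x,H):x\in X_{H_0},\ H\in\Lambda_x\}$ maps onto $X^*$. Its dimension is at most $2\delta+1$, so $X_H\cap X_{H_0}$ is finite for general $H$. Now consider
\[
\cP=\{(x,H,H'):\ H,H'\in\Lambda_x\}\longrightarrow X^*\times X^*.
\]
Both sides are projective varieties of dimension $4\delta+2$, and we have just found a finite non-empty fibre. Hence the map is surjective. Any two points of $X^*$ therefore lie in a linear space $\Lambda_x\subset X^*$, so $X^*$ is linear. As $\dim X^*<N$, all tangent hyperplanes have a common point, and $X$ is strange. This contradicts Theorem \ref{strange}, because $X$ has codimension $\delta+2$ in its span.
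\end{proof}

\begin{Lemma}\label{trisecant}
For general $x,y\in X$, the line $\langle x,y\rangle$ meets $X$ in the reduced scheme $\{x,y\}$.
\end{Lemma}

\begin{proof}
No tangent space contains $X$, so $y\notin T_x$ and $x\notin T_y$ for a general pair. Consider the triples $(x,y,w)$ of distinct points of $X$ on a line not contained in $X$. The three projections of this set to $X\times X$ have finite fibres. If the lemma fails, some component $\cT$ has dimension $2n$, and it dominates $X\times X$ under each projection. By Theorem \ref{terracini}, we may shrink $\cT$ so that $\langle T_y,T_w\rangle$ is always a hyperplane.

Fix an $x$ which occurs in $\cT$. The corresponding points $y$ are dense in $X$. So we can choose $(x,y,w)\in\cT$ such that projection from $x$ sends $y$, and hence $w$, to a smooth point of the closure of the image of $X$. Then $T_y$ and $T_w$ project into a single space of dimension at most $n$. This gives $\dim\langle T_y,T_w\rangle\leq n+1<N-1$, a contradiction.
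\end{proof}

We fix a dense open set $\cA^\circ\subset\cA$ of triples $(x,y,z)$ such that $z\in\Ssm$ and the pair $(x,y)$ satisfies the conclusions of Theorem \ref{terracini} and Lemma \ref{trisecant}. For these triples, $T_zS=\langle T_x,T_y\rangle$. We also fix a dense open set $S^\circ\subset S$ contained in the image of $\cA^\circ$.

\subsection{Quadrics on $X$}

We now construct the analogues of the conic planes of the Veronese surface. A {\it contact pair} $(J,H)$ consists of a subspace $J\subset S$ of dimension $\delta+1$ and a hyperplane $H\supset J$ such that
\[
H\subset T_uS\ \text{ for all }u\in J,\qquad\text{and}\qquad \dim(J\cap X_H)\geq\delta .
\]
These conditions are closed. We denote by $\pi_J:\bP^N\setminus J\to\bP^n$ the projection from $J$.

\begin{Lemma}\label{contact}
Let $(J,H)$ be a contact pair.
\begin{itemize}
\item[(i)] If $(x,y,z)\in\cA$ and $z\in J\cap\Ssm$, then each of $x$ and $y$ lies on a $\delta$-dimensional subvariety of $X\cap J$.
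\item[(ii)] Either $\pi_J(X\setminus J)$ is dense in $\bP^n$, or $S$ is a cone with vertex $J$. The latter is impossible if $J$ meets $\Ssm$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) The smooth subvariety $J\cap\Ssm$ of $\Ssm$ is locally defined by $2\delta$ equations. So a component $G$ through $(x,y,z)$ of its preimage in $\cA$ has dimension at least $2\delta+1$. The closures $Y,Y'$ of the two projections of $G$ to $X$ lie in $X_H$, and hence have dimension at most $\delta$. Therefore both have dimension $\delta$, and $G$ is dense in $\{(a,b,u)\in\cA:a\in Y,\ b\in Y'\}$. It follows that $S(Y,Y')\subset J$, and so $Y,Y'\subset J$.

(ii) Let $Y\subset J$ be a $\delta$-dimensional component of $X_H$. Then $S=S(Y,X)\subset S(J,X)$. If $\pi_J(X\setminus J)$ is not dense, the cone $S(J,X)$ has dimension at most $N-1$, so it equals $S$. Finally, $S$ is not linear, so it is singular at any vertex.
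\end{proof}

\begin{Lemma}\label{quadric}
Let $(x,y,z)\in\cA^\circ$ and $H=T_zS$. Then there is a contact pair $(J,H)$ with $x,y\in J$. Moreover, $J=S(Y,Y')$ for two components $Y,Y'$ of $X_H$, possibly equal, and the set $X\cap J=Y\cup Y'$ is a hypersurface of degree $2$ in $J$.
\end{Lemma}

\begin{proof}
Take a component of $\cA_z$ through $(x,y,z)$, and let $Y\ni x$ and $Y'\ni y$ be the components of $X_H$ given by Lemma \ref{basic}(iii). Put $J=S(Y,Y')$ and
\[
\cB=\{(a,b,u)\in\cA:\ a\in Y,\ b\in Y'\}.
\]
The variety $\cB$ has dimension $2\delta+1$, dominates $J$, and meets $\cA^\circ$. Let $(a,b,u)\in\cB$ be general. Then $T_uS=\langle T_a,T_b\rangle=H$, the point $u$ is smooth on $J$, and $Y$ and $Y'$ are the only components of $X_H$ through $a$ and $b$, respectively.

By Lemma \ref{basic}(iii), a component of $\cA_u$ through $(a,b,u)$ has dimension $\delta$, lies in $\cB$ and dominates $Y$. Hence $\dim J\leq\delta+1$, and $J$ contains the cone $S(u,Y)$, which has dimension $\delta+1$. Thus $J$ is a cone with a smooth vertex, and so it is a linear space of dimension $\delta+1$. The inclusion $H\subset T_uS$ extends from general $u$ to all $u\in J$, so $(J,H)$ is a contact pair.

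The line $\langle x,y\rangle\subset J$ meets $X$ in two reduced points. So $Y\cup Y'$ has degree $2$, and $X\cap J$ contains no other $\delta$-dimensional subvariety. If $w\in X\cap J$ were outside $Y\cup Y'$, the line $\langle w,z\rangle$ would meet $Y\cup Y'$ in a point $w'$. Lemma \ref{contact}(i), applied to $(w,w',z)$, would then put $w$ on such a subvariety.
\end{proof}

\begin{Lemma}\label{injective}
Let $(J,H)$ be as in Lemma \ref{quadric}. Then a general fibre of $\pi_J:X\setminus J\to\bP^n$ consists of one point.
\end{Lemma}

\begin{proof}
By Lemma \ref{contact}(ii), the map is dominant, so it has finite fibres on a dense open set $V\subset X\setminus H$.

Let $(x,x',z')\in\cA^\circ$ be general, and let $J'$ be the subspace given for it by Lemma \ref{quadric}. Since $S(Y,X)=S$, the point $z'$ lies on a secant through a point $y\in Y$. By Lemma \ref{contact}(i), $y$ lies on the quadric $Q'=X\cap J'$. As $T_y\subset H$ and $x,x'\notin H$, neither $\langle y,x\rangle$ nor $\langle y,x'\rangle$ lies in $X$. The line $\langle x,x'\rangle$ does not lie in $X$ either. Hence $x,x',y$ span a plane which meets $Q'$ in a smooth conic.

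Since $\pi_J(x)\neq\pi_J(x')$, this plane meets $J$ only in $y$. So $\pi_J$ induces an isomorphism from the conic to the line $\ell=\langle\pi_J(x),\pi_J(x')\rangle$. Its inverse $\sigma_{x'}:\ell\to X$ sends $\pi_J(x)$ to $x$ and $\pi_J(x')$ to $x'$.

The set $V\times_{\bP^n}V$ has dimension $n$, so the diagonal is one of its components. Fix a general $x$. Then $(x,x)$ lies on no other component, and $\sigma_{x'}$ is defined for all $x'$ in a dense open subset of $X$. This subset contains the whole of a general fibre. If $x'$ and $x''$ lie in such a fibre, then $(\sigma_{x'},\sigma_{x''})$ maps a neighbourhood of $\pi_J(x)$ in $\ell$ to an irreducible curve in $V\times_{\bP^n}V$ through $(x,x)$. This curve lies in the diagonal, so $\sigma_{x'}=\sigma_{x''}$ and $x'=x''$.
\end{proof}

\subsection{The secant hypersurface}

Let $f$ be the irreducible form defining $S$. We use the same letter for a point and for a vector representing it.

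\begin{Theorem}\label{cubic}
The hypersurface $S$ is a cubic.
\end{Theorem}

\begin{proof}
Let $z\in S^\circ$, and take $J$, $H$ and $Y$ as in Lemma \ref{quadric} for a triple of $\cA^\circ$ over $z$. We claim that, for general $x\in X$,
\begin{equation}\label{section}
S\cap\langle J,x\rangle=J\cup S(x,Y).
\end{equation}
Indeed, the lines joining $Y$ to $X\setminus J$ cover $S=S(Y,X)$ outside a closed set of dimension at most $N-2$. That set meets the general fibre $\langle J,x\rangle\setminus J$ of $\pi_J$ in dimension at most $\delta$. Every component of $S\cap\langle J,x\rangle$ has dimension at least $\delta+1$. So a general point of a component other than $J$ lies on a line joining $Y$ to a point $x'\in X\setminus J$ with $\pi_J(x')=\pi_J(x)$. By Lemma \ref{injective}, $x'=x$, which proves \eqref{section}.

By \eqref{section}, the line $\langle x,z\rangle$ meets $S$ only in $x$ and $z$. It is transversal at $z$, because $x\notin H$. Its intersection multiplicity at $x$ is therefore $e-1$, where $e=\deg f$. Write $f(x+\lambda z)=\sum_i\lambda^if_i(x,z)$, with $f_i$ of degree $i$ in $z$. For $i\leq e-2$, we have shown that $f_i(x,z)=0$ for each $z\in S^\circ$ and general $x\in X$. So $f_i$ vanishes on $X\times S$. As $i<e$, the form $f_i(x,\cdot)$ is zero for every $x\in X$. Thus $S$ has multiplicity at least $e-1$ at each point of $X$.

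Finally, take $(x,y,z)\in\cA^\circ$ and $w\in X\setminus T_zS$. The plane $\langle x,y,w\rangle$ is not contained in $S$, so $f(\alpha x+\beta y+\gamma w)$ is a non-zero form of degree $e$. It has degree at most $1$ in each of $\alpha,\beta,\gamma$, by the multiplicity bound. It is divisible by $\alpha\beta\gamma$, because secant lines lie in $S$. Hence $e=3$.
\end{proof}

Given a contact pair $(J,H)$, choose coordinates $(j,w,s)\in k^{\delta+2}\times k^n\times k$ with $J=\{w=0,\ s=0\}$ and $H=\{s=0\}$. Since $f$ and the $\partial f/\partial w_i$ vanish on $J$, we have
\begin{equation}\label{normalform}
f=s\,g(j)+b(j;w,s)+c(w,s),
\end{equation}
where $g$ is a quadratic form, $b$ is linear in $j$ and quadratic in $(w,s)$, and $c$ is a cubic form. Note that $J\cap\Sing S=\{g=0\}$.

\begin{Lemma}\label{nocone}
The hypersurface $S$ is not a cone.
\end{Lemma}

\begin{proof}
Suppose that $f$ is invariant under translation by the multiples of a vector $r\neq0$. Let $(x,y,z)\in\cA^\circ$ with $z\in S^\circ$, and let $(J,H)$ be given by Lemma \ref{quadric}. At every point of $\langle r,J\rangle\cap S^\circ$, the tangent hyperplane of $S$ is $H$. By Lemma \ref{quadric}, each such point lies in a $(\delta+1)$-dimensional join of two components of $X_H$. There are only finitely many of these joins, so $\dim\langle r,J\rangle=\delta+1$ and $r\in J$.

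By \eqref{normalform}, $g$ is invariant under the same translations. It is non-zero because $z$ is smooth, and it vanishes on the hypersurface $X\cap J$ of degree $2$. So $X\cap J=\{g=0\}$ is a cone with vertex $r$. Thus $\langle r,x\rangle\subset X$ for general $x$, and $X$ is a smooth non-linear cone, which is impossible.
\end{proof}

\begin{Theorem}\label{smoothquadrics}
We have $\Sing S=X$. For every contact pair $(J,H)$, the set $X\cap J$ is a smooth quadric of dimension $\delta$.
\end{Theorem}

\begin{proof}
Let $(J,H)$ be any contact pair. By Lemmas \ref{contact}(ii) and \ref{nocone}, $\pi_J(X\setminus J)$ is dense in $\bP^n$. Suppose that $g$ and all its partial derivatives vanish at a non-zero vector $r\in k^{\delta+2}$. Then $g(j+\lambda r)=g(j)$, so
\[
f(j+\lambda r,w,s)=f(j,w,s)+\lambda\, b(r;w,s).
\]
The form $b(r;w,s)$ is a derivative of $f$, so it vanishes on $X$. It depends only on $(w,s)$, and hence is zero. Thus $S$ is a cone, contrary to Lemma \ref{nocone}. This shows that $g$ defines a smooth quadric, and it remains to prove that $\Sing S\subset X$.

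Let $u\in\Sing S$. Since $f$ is a cubic, $f(z+\lambda u)=f(z)+\lambda\,df_z(u)$ for all $z$. By Lemma \ref{nocone}, the quadratic form $z\mapsto df_z(u)$ is non-zero, so it does not vanish on $S$. Hence $u\notin T_zS$ for some $z\in S^\circ$, and there is a contact pair $(J,H)$ with $u\notin H$. In the chart $s=1$, consider
\[
\phi:\Sing S\setminus H\longrightarrow\bA^n,\qquad (j,w,1)\longmapsto w .
\]

If $(j,w,1)$ is singular, then $f(j+h,w,1)=g(h)$ for all $h$. As the quadric is smooth, $(j+h,w,1)$ can be singular only for $h=0$. So $\phi$ is injective.

On $\Sing S\setminus H$, the equations $\partial f/\partial j_i=0$ express each $\partial g/\partial j_i$ as a polynomial in $w$. They also give $2g+b=0$, which together with $f=0$ yields $g(j)=c(w,1)$. The forms $g$ and $\partial g/\partial j_i$ have no common zero other than $0$, so $k[j]$ is a finite module over the algebra that they generate. Hence $\phi$ is finite.

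It follows that $\phi(X\setminus H)$ is closed. It is also dense, so it equals $\bA^n$. As $\phi$ is injective, $u\in X$.
\end{proof}

We can now check the hypotheses of Theorem \ref{MM}.

\begin{proof}[Proof of Theorem \ref{severi}]
The varieties in Table \ref{table} are homogeneous, hence smooth, and they span spaces of the stated dimensions. Each lies in the singular locus of the cubic in the last column. A line joining two singular points of a cubic lies in the cubic, so all four are Severi varieties.

Conversely, let $X$ be a Severi variety. The triples $(z,J,H)$, where $(J,H)$ is a contact pair and $z\in J$, form a projective algebraic set. By Lemma \ref{quadric}, it has an irreducible component $\cJ$ which maps onto $S$. Let $\Xi$ be the closed set of subspaces $J$ occurring in $\cJ$. By Theorem \ref{smoothquadrics}, each of them meets $X$ in a smooth $\delta$-dimensional quadric. Condition (MM3) holds because $\dim T_x=2\delta$.

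If $(x,y,z)\in\cA^\circ$, choose $(z,J,H)\in\cJ$. Then $x,y\in J$ by Lemma \ref{contact}(i). So (MM1) holds for a general pair, and hence for all pairs, since $\Xi$ is closed.

Next, any two members of $\Xi$ have a common point on $X$. Indeed, fix $J_1\in\Xi$. It contains a $\delta$-dimensional component $Y$ of a contact locus, and $S(Y,X)=S$. For general $(z,J,H)\in\cJ$, the point $z$ is therefore smooth and lies on a secant through a point of $Y$. By Lemma \ref{contact}(i), $J$ meets $Y$. This is a closed condition, so it holds on all of $\cJ$.

Finally, suppose that $J_1,J_2\in\Xi$ have a common point $z\notin X$, and choose $y\in X\cap J_1\cap J_2$. The line $\langle y,z\rangle$ has infinitely many points outside $X$, while the nucleus of the quadric $Q_2=X\cap J_2$ has at most one point. Moving $z$ along this line, we may assume that $z\notin X\cup\Nuc(Q_2)$. For general $a\in Q_2$, the line $\langle a,z\rangle$ then meets $Q_2$ in two distinct points. By Theorem \ref{smoothquadrics}, $z\in\Ssm$, so Lemma \ref{contact}(i) gives $a\in J_1$. Hence $Q_2\subset J_1$ and $J_1=J_2$. This proves (MM2), and Theorem \ref{MM} identifies $X$.
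\end{proof}

\begin{Remark}
It is necessary to move $z$ in the last paragraph. For the Veronese surface with $p=2$, the points of the nucleus plane are smooth points of $S$, but none of them lies on a line joining two distinct points of $X$. Moreover, every tangent hyperplane of $S$ contains the nucleus plane, so biduality fails for $S$ itself.
\end{Remark}

\section{Comparison with previous work}\label{comparison}

The intermediate goals of Section \ref{main2} are those of Zak \cite[Chapter IV]{zak} and of Lazarsfeld and Van de Ven \cite{LV}: the secants through a point of $S\setminus X$ determine a smooth quadric, and $S$ is a cubic with singular locus $X$. The new ingredients are Theorem \ref{terracini} and the proofs of these statements without generic smoothness or biduality. The passage from the quadrics to the four varieties is entirely due to Schillewaert and Van Maldeghem \cite{SVM}, who take (MM1)--(MM3) as axioms. Our contribution is to derive these axioms from the definition of a Severi variety when $p>0$. To our knowledge, the classification in positive characteristic was previously available only for surfaces \cite{dale}.

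Equations of strange varieties in which $t$ occurs only through a $p$-th power were used by Bayer and Hefez \cite{BH} for curves, and by Furukawa \cite{furukawa}. Furukawa also uses an incidence variety, to deduce from one member with an isolated singularity that a whole family of strange complete intersections is singular. Lemma \ref{notdominant} rests on the same principle. His argument varies the defining equations, and so needs an irreducible parameter space. We keep the variety fixed and vary the form $du$, which is possible in any codimension. The case $q=2$ with $n$ odd, where no non-degenerate zero exists, is handled by Pl\"ucker coordinates, in a step that resembles the correspondence between nuclei and lines used in \cite{AL}.

For $p=0$, Theorem \ref{wahl} holds for all ample $L$ by \cite{wahl,ADK}. For $p>0$, the case $r=1$ was proved for complete intersections in \cite{furukawa}, where the passage from a twisted vector field to a nucleus uses $H^1(X,L^{-1})=0$. Fujino and Sato \cite{FS} have recently treated smooth toric varieties. Theorem \ref{wahl} needs no vanishing hypothesis and applies to every smooth projective variety. We make no claim for line bundles that are ample but not very ample.

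\end{document}
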